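\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\spe}{sp}
\newcommand{\oo}{\mathcal O}
\newcommand{\ff}{\mathcal F}
\newcommand{\g}{\mathcal G}
\newcommand{\Z}{\mathbb Z}
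\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fK}{\mathfrak K}

\title[Riemann--Roch for rigid spaces]{On the Riemann--Roch theorem for singular rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the Riemann--Roch theorem of Baum, Fulton and MacPherson to quasi-compact separated rigid analytic spaces over an algebraically closed non-archimedean field of any characteristic. The theorem holds in $\ell$-adic \'etale homology for every prime $\ell$ invertible in the field, even if $\ell$ is the residue characteristic. It contains the Grothendieck--Riemann--Roch formula for all proper maps between smooth spaces.
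\end{abstract}
\maketitle

\section{Introduction}

Our conventions are collected in \S\ref{notation}.

Let $C$ be a complete algebraically closed non-archimedean field, and let $\ell$ be a prime different from $\operatorname{char}C$. By a \emph{space} we mean a quasi-compact separated rigid analytic space over $C$. A space $X$ has a Grothendieck group $G_0(X)$ of coherent sheaves, an \'etale cohomology ring $H^*(X)$ and \'etale Borel--Moore homology groups $H_*(X)$, the last two with coefficients in $\Q_\ell$. Both $G_0$ and $H_*$ are covariant for proper maps, and a perfect complex $P$ on $X$ has a Chern character $\ch(P)$ in $H^*(X)$.

For algebraic varieties, $G_0$ and $H_*$ are related by the Riemann--Roch transformation of Baum, Fulton and MacPherson \cite{BFM}, which Fulton and Gillet \cite{FG} extended beyond the quasi-projective case. These proofs depend on projective embeddings and on Chow's lemma, which are not available in analytic geometry. Over the complex numbers the difficulty was overcome by O'Brian, Toledo and Tong \cite{OTT} for manifolds, and by Levy \cite{Le} for singular spaces.

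In non-archimedean geometry, the best result that we know of is due to Andreychev. He uses the $K$-theory of nuclear modules and works over rather general analytic adic bases. For rigid spaces over $C$ he obtains:

\begin{theorem}[{\cite[Satz 6.1]{An}}]\label{And}
Let $X$ and $Y$ be smooth and proper over a space $S$, and let $f\colon X\to Y$ be an $S$-morphism. For every perfect complex $P$ on $X$,
\[
\ch(Rf_*P)\td(T_{Y/S})=f_*\bigl[\ch(P)\td(T_{X/S})\bigr].
\]
\end{theorem}

This does not cover the map from a singular proper space to a point, or a family with singular fibres over a disc. It leaves the following question.

\medskip
\noindent\textbf{Problem.} \emph{Is there a Riemann--Roch theorem for arbitrary proper maps between rigid spaces with arbitrary singularities?}
\medskip

We answer it affirmatively.

\begin{theorem}\label{Main}
There are homomorphisms $\tau_X\colon G_0(X)\to\bigoplus_iH_{2i}(X)$, defined for all spaces $X$, with the following properties.
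\begin{enumerate}
\item[(i)] If $f\colon X\to Y$ is proper, then $\tau_Y(Rf_*\ff)=f_*\tau_X(\ff)$.
\item[(ii)] If $P$ is a perfect complex on $X$, then $\tau_X(P\otimes\ff)=\ch(P)\cap\tau_X(\ff)$.
\item[(iii)] If $X$ is smooth, then $\tau_X(\oo_X)=\td(X)\cap[X]$.
\end{enumerate}
If $\operatorname{char}C=0$, these properties determine the maps $\tau_X$.
\end{theorem}

The case $C=\mathbb C_p$, $\ell=p$ is included. For smooth spaces the theorem takes the following form, in which $f$ need be neither smooth nor projective, and $X$ and $Y$ need not be proper.

\begin{theorem}\label{GRR}
Let $f\colon X\to Y$ be a proper map of smooth spaces and let $\ff$ be a coherent sheaf on $X$. Then, in $H^*(Y)$,
\[
\ch(Rf_*\ff)\td(Y)=f_*\bigl[\ch(\ff)\td(X)\bigr].
\]
\end{theorem}

Taking $Y$ to be a point in Theorem \ref{Main} gives a singular Hirzebruch formula, whose complex analytic counterpart is due to Fulton \cite{Fu1}.

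\begin{corollary}
For every proper space $X$ and every perfect complex $P$ on $X$, one has $\chi(X,P)=\int_X\ch(P)\cap\tau_X(\oo_X)$.
\end{corollary}

We use neither Theorem \ref{And} nor nuclear modules, and we do not recover the relative statement of that theorem over a singular base.

In characteristic zero, formal models show that the direct image is given by integration against \emph{some} cohomology class, compatibly with products. This class is then computed on the diagonal. That way of computing it is the one by which Grivaux \cite{Gr} identified Kashiwara's Euler class of a complex manifold with the Todd class, and we also borrow his treatment of closed immersions; see \cite{CS} for a related argument. Like \cite{An}, we use the $K(1)$-localization of continuous $K$-theory \cite{KST}. Singular spaces are reached by resolution, in the manner of \cite{Fu1,FG}.

In positive characteristic, where resolution is unavailable, we define $\tau_X$ directly by specialization to the special fibre of a model. We compute it on smooth spaces with the Frobenius argument of Pink and R\"ossler \cite{PR}.

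\section{Notation and basic results}\label{notation}

We write $R$ for the valuation ring of $C$, $k$ for its residue field and $\pi$ for a pseudo-uniformizer. Rigid spaces are regarded as adic spaces. Formal models are admissible formal $R$-schemes \cite{BL}. The generic and special fibres of $\fX$ are $\fX_\eta$ and $\fX_s$, and $\fX_n$ is its reduction modulo $\pi^n$. Tensor products and pullbacks of complexes are derived. For $X$ smooth, $\td(X)$ is the Todd class of $T_X$.

\subsection*{\'Etale homology}
Put $\Lambda_m=\Z/\ell^m$. We fix a generator of $\Z_\ell(1)$ and omit Tate twists. The $\ell$-cohomological dimension of a space is at most twice its dimension \cite[\S 2.8]{Hu}. Let $\omega_{X,m}$ be the dualizing complex with coefficients in $\Lambda_m$; it equals $\Lambda_m[2d]$ if $X$ is smooth of dimension $d$. We set
\[
H^i(X)=\bigl(\varprojlim H^i(X,\Lambda_m)\bigr)\otimes\Q,\qquad
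H_i(X)=\bigl(\varprojlim H^{-i}(X,\omega_{X,m})\bigr)\otimes\Q,
\]
and define $H^i_Z(X)$ similarly for a closed analytic subset $Z$. The projective bundle formula holds, so vector bundles have Chern classes and the splitting principle applies.

A proper map $f\colon X\to Y$ has traces $\Tr_f\colon Rf_*\omega_{X,m}\to\omega_{Y,m}$, compatible as $m$ varies. They define the maps $f_*$, with or without supports, and these satisfy the projection formula. We need the following facts.
\begin{enumerate}
\item[(T1)] Traces are compatible with composition.
\item[(T2)] The map $a\mapsto\Tr_f\circ Rf_*(a)$ is a bijection from $H^i(X,\omega_{X,m})$ to $\Hom(Rf_*\Lambda_m,\omega_{Y,m}[i])$.
\item[(T3)] For a closed immersion of smooth spaces the trace is the cycle class map. It commutes with transversal pullback, and the class of a divisor $D$ is $c_1(\oo(D))$.
\item[(T4)] Let $X$, $Y$, $S$ be smooth and put $f_S=\id_S\times f$. The base change map $\pr_Y^*Rf_*\Lambda_m\to Rf_{S*}\Lambda_m$ is an isomorphism and identifies $\pr_Y^*\Tr_f$ with $\Tr_{f_S}$.
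\end{enumerate}
For $\ell$ invertible in $k$ this is Huber's duality theory \cite[Ch.~5 and 7]{Hu}. For $\operatorname{char}C=0$ and any $\ell$, the dualizing complex and proper base change are in \cite[\S 3]{BH}, and the remaining assertions are in \cite[Theorem 1.1.1, \S 3, \S\S 6--7]{LRZ}. The last assertion of (T4) holds because $\Tr_f$ is the cycle class map of the graph followed by the trace of the smooth projection $X\times Y\to Y$, and both commute with this base change.

\subsection*{\'Etale $K$-theory}
Let $\mathcal S$ be the stable $\infty$-category of spectra whose homotopy groups are finitely generated $\Z_\ell$-modules. It contains the $\ell$-complete sphere $\Sph$. Sheaves of spectra are hypercomplete \'etale sheaves. For $E$ in $\mathcal S$, let $E_X$ be the $\ell$-completion of the constant sheaf on $X$. We write $E(X)$ for its sections and $E_Z(X)$ for its sections supported in $Z$.

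We write $K$ for non-connective $K$-theory of perfect complexes, $G$ for $K$-theory of coherent sheaves, and $L$ for $K(1)$-localization at $\ell$. Recall that $L$ kills spectra that are bounded above. By Suslin's theorem, $\KU:=LK(\kappa)$ has homotopy ring $\Z_\ell[\beta^{\pm1}]$ for every algebraically closed field $\kappa$ in which $\ell\neq0$, and it is invariant under extension of such fields. The Bott element $\beta$ has degree $2$ and comes from the chosen generator of $\Z_\ell(1)$, through the map $\Sigma^\infty_+B\mu_{\ell^\infty}\to K(\kappa)$.

\begin{theorem}[{\cite{Th}, \cite[Theorem 7.14]{CM}, \cite{Ga}}]\label{Thom}
Let $V$ be a quasi-compact quasi-separated $\kappa$-scheme of finite Krull dimension whose residue fields have bounded $\ell$-cohomological dimension. Then $LK$ is a hypersheaf on $V_{\text{\rm\'et}}$, and $\KU_V\to LK$ is an equivalence. If $V$ is of finite type over $\kappa$, then $LG$ is also a hypersheaf.
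\end{theorem}

\begin{lemma}\label{aff}
For an affinoid $C$-algebra $A$ there is a natural equivalence of ring spectra $LK(A)\simeq\KU(\Spa A)$.
\end{lemma}

\begin{proof}
Let $d=\dim A$. The scheme $\Spec A$ has cohomological dimension at most $d$ \cite[Theorem 3.1]{GZ}. Let $j$ be the inclusion of one of its points. By Gabber's bound for fraction fields of strictly local noetherian domains \cite[Exp.~XVIII$_{\rm A}$]{ILO}, $R^ij_*$ vanishes on $\ell$-torsion sheaves for $i>2d$. So the residue fields have $\ell$-cohomological dimension at most $3d$, and $LK(A)\simeq\KU(\Spec A)$.

Next, $\Spec A$ and $\Spa A$ have the same cohomology with finite constant coefficients \cite[\S 3.2]{Hu}. Postnikov towers converge on both sites, which gives the result.
\end{proof}

Passing to the limit over affinoids, we get a natural ring map $\cl\colon K(X)\to\KU(X)$ for every rigid space $X$, quasi-compact or not. A perfect complex that is acyclic outside $Z$ therefore has a class in $\pi_0\KU_Z(X)$.

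\subsection*{The Chern character}
An exact functor $\Phi$ from $\mathcal S$ to $\ell$-complete spectra has \emph{finite amplitude} if there is $c$ such that $\pi_i\Phi(E)=0$ whenever $\pi_jE=0$ for $|j-i|\le c$. This can be tested modulo $\ell$. For instance, $E\mapsto E_Z(X)$ has finite amplitude, by Postnikov towers and finiteness of cohomological dimension.

\begin{lemma}\label{rat}
If $\Phi$ has finite amplitude, the natural map
\[
\pi_*\Phi(\Sph)\otimes_{\Z_\ell}\pi_*E\otimes\Q\longrightarrow\pi_*\Phi(E)\otimes\Q
\]
is bijective for all $E$ in $\mathcal S$.
\end{lemma}

\begin{proof}
Each $\pi_i\Phi(E)$ depends on only finitely many Postnikov layers of $E$. It is therefore torsion if all $\pi_jE$ are finite. This applies to the fibre of $\Sph\to H\Z_\ell$, so the lemma holds for $E=H\Z_\ell$, and $\pi_*\Phi(\Sph)\otimes\Q$ lies in finitely many degrees. Both sides are homological functors of $E$. The lemma follows for bounded $E$ by induction on the layers, and then for all $E$.
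\end{proof}

Thus every $x\in\pi_0\Phi(\KU)$ satisfies a relation
\begin{equation}\label{dec}
Nx=\sum_j\beta^jx_j,\qquad x_j\in\pi_{-2j}\Phi(\Sph),
\end{equation}
with $N\geq1$ and finitely many terms. We put $\ch(x)=N^{-1}\sum_jh(x_j)$, where $h$ is induced by $\Sph\to H\Z_\ell$. This is independent of choices, natural in $\Phi$ and compatible with products. Applied to $\cl(P)$, it gives $\ch_Z(P)\in H^*_Z(X)$ for a perfect complex $P$ acyclic outside $Z$.

\begin{lemma}
For vector bundles, $\ch$ is the usual Chern character.
\end{lemma}

\begin{proof}
It suffices to treat a line bundle $\mathcal L$. Let $E$ be the $\ell$-completion of $\Sigma^\infty_+B\mu_{\ell^\infty}$, that is, of $\Sigma^\infty_+\mathbb{CP}^\infty$. The \'etale sheaf $\mathbb G_m/\mu_{\ell^\infty}$ is uniquely $\ell$-divisible, so $E_X$ is the $\ell$-completion of $\Sigma^\infty_+B\mathbb G_m$. Hence $\cl(\mathcal L)$ lifts along the ring map $E\to\KU$ to a class in $\pi_0E(X)$.

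We have $\pi_*E\otimes\Q=\Q_\ell[\beta]$, so by Lemma \ref{rat} this class is rationally of the form $\sum\beta^jx_j$. The universal class $c_1^j\colon E\to\Sigma^{2j}H\Z_\ell$ takes the value $j!$ on $\beta^j$. Therefore $c_1(\mathcal L)^j=j!\,h(x_j)$.
\end{proof}

\section{Proof of Theorem \ref{Main} in characteristic zero}

We begin with closed immersions. This first statement holds in every characteristic.

\begin{proposition}\label{closed}
Let $i\colon Z\to Y$ be a closed immersion of smooth spaces with normal bundle $\mathcal N$, and let $\ff$ be coherent on $Z$. Then
\[
\ch_Z(i_*\ff)=i_*\bigl[\ch(\ff)\td(\mathcal N)^{-1}\bigr]\quad\text{in }H^*_Z(Y).
\]
\end{proposition}

\begin{proof}
We follow \cite[\S 15.2]{Fu2} and \cite[Proposition 3.1]{Gr}. By (T2), $i_*\colon H^*(Z)\to H^*_Z(Y)$ is bijective, so $\ch_Z(i_*\ff)=i_*b$ for a unique class $b$. By (T3) and Tor-independence, $b$ is compatible with transversal pullback.

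Form the corresponding class for $\pr_Z^*\ff$ and the embedding of $Z\times\PP^1$ in the blow-up of $Y\times\PP^1$ along $Z\times\{0\}$. Its restrictions to $Z\times\{\infty\}$ and $Z\times\{0\}$ agree, by the projective bundle formula. Both $Y\times\{\infty\}$ and the exceptional divisor are transversal to $Z\times\PP^1$. So we may assume that $Y=\PP(\mathcal N\oplus\oo_Z)$, with projection $r$, and that $i$ is the zero section.

Now $Z$ is the transversal zero locus of the tautological section of $\mathcal Q=r^*\mathcal N(1)$, and $i^*\mathcal Q=\mathcal N$. We have $c_{\rm top}(\mathcal Q)=i_*1$: by the splitting principle we may assume that $\mathcal N$ has a complete flag, and then $i$ is a composite of divisors to which (T3) applies. The Koszul complex gives, in $H^*(Y)$,
\[
\ch(i_*\ff)=r^*\ch(\ff)\,c_{\rm top}(\mathcal Q)\td(\mathcal Q)^{-1}
=i_*\bigl[\ch(\ff)\td(\mathcal N)^{-1}\bigr].
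\]
Applying $r_*$ gives the value of $b$.
\end{proof}

For the rest of this section, $\operatorname{char}C=0$. Until Theorem \ref{GRR} is proved, we fix a proper map $f\colon X\to Y$ of smooth spaces and a coherent sheaf $\ff$ on $X$. Choose a model $\fX\to\fY$ of $f$, which is proper by \cite{Te1}, and a coherent model $\mathfrak F$ of $\ff$.

For an admissible formal scheme $\fT$ over $\fY$, let $\fX_{\fT}$ be the \emph{derived} $\pi$-adic fibre product $\fX\times_{\fY}\fT$. It has the following local description. Take affine opens $\Spf A\subset\fX$ and $\Spf B'\subset\fT$ over $\Spf B\subset\fY$. Write $A$ as a quotient of $D=B\langle x_1,\dots,x_r\rangle$, and put $D'=B'\langle x_1,\dots,x_r\rangle$. The ring $D$ is coherent, so $A$ has a resolution by finite free $D$-modules, and the corresponding chart of $\fX_{\fT}$ has ring $A\otimes^L_DD'$.

If $T=\fT_\eta$ is smooth over $Y$, then $D'[1/\pi]$ is flat over $D[1/\pi]$. In that case the generic fibre of $\fX_\fT$ is the ordinary rigid space $X_T=X\times_YT$.

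\begin{lemma}\label{kernel}
There are an admissible blow-up $\fY'\to\fY$ and a complex $\fK$ on $\fX_{\fY'}$ with generic fibre $\ff$ which, on each chart of a finite cover as above, is represented over $D'$ by a finite complex of coherent $D'$-modules flat over $B'$.
\end{lemma}

\begin{proof}
Fix a finite cover by charts and an integer $e>\dim Y$. On each chart, resolve $\mathfrak F$ by a complex $M_\bullet$ of finite free $D$-modules, and put $Q=\coker(M_{e+1}\to M_e)$. The ring $B[1/\pi]$ is regular of dimension less than $e$, so $Q[1/\pi]$ is flat over it.

By the flattening theorem \cite[II, Theorem 4.1]{BL}, there is an admissible blow-up $\fY'$ on whose affine opens $\Spf B'$ the module $Q'/Q'_{\rm tors}$ is flat over $B'$. Here $Q'$ is the underived base change of $Q$ to $D'$, and $Q'_{\rm tors}$ is its $\pi$-power torsion. This property persists under further blow-ups, so one blow-up serves all charts.

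Let $\fK$ be the homological truncation $\tau_{\le e-1}$ of the pullback of $\mathfrak F$ to $\fX_{\fY'}$. That pullback is represented by $M'_\bullet=M_\bullet\otimes_DD'$, whose higher homology is torsion. Since $M'_{e-1}$ is torsion-free,
\[
H_e(M'_\bullet)=\ker(Q'\to M'_{e-1})=Q'_{\rm tors}.
\]
Hence $\fK$ is represented by $Q'/Q'_{\rm tors}\to M'_{e-1}\to\dots\to M'_0$.
\end{proof}

For a derived $\pi$-adic formal scheme $\fZ$ we have $\Perf(\fZ)=\varprojlim\Perf(\fZ_n)$. Let $\Perf^t(\fZ)$ be the full subcategory of objects killed by a power of $\pi$, and $K^t(\fZ)$ its $K$-theory.

\begin{lemma}\label{loc}
Let $\fT$ be affine, with generic fibre smooth over $Y$.
\begin{enumerate}
\item[(i)] The presheaf $K^t$ is a Zariski sheaf on the quasi-compact opens $\fZ$ of $\fX_\fT$.
\item[(ii)] For such $\fZ$, the category $\Perf(\fZ_\eta)$ is the idempotent completion of $\Perf(\fZ)/\Perf^t(\fZ)$.
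\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of affines needed to cover $\fZ$. Write $\fZ=\fU\cup\fV$ with $\fU=\Spf A'$ affine, and put $\fW=\fU\cap\fV$.

Completion does not change torsion modules. So torsion complexes on $\fW$ are the complexes supported on $\{\pi=0\}$ in a quasi-compact open of $\Spec A'$. The localization theorem of Thomason and Neeman \cite[Theorem 2.1]{Ne} then gives two facts:
\begin{enumerate}
\item[(a)] the functor $\Perf^t(\fU)\to\Perf^t(\fW)$ is a Verdier quotient up to direct summands;
\item[(b)] if $P\in\Perf(\fU)$ and $Q\in\Perf^t(\fW)$ has class zero in $K^t_0(\fW)$, then any morphism $Q\to P|_\fW$ extends to a morphism $\widetilde Q\to P$ with $\widetilde Q\in\Perf^t(\fU)$.
\end{enumerate}

The functor $\Perf^t(\fZ)\to\Perf^t(\fV)$ is a base change of the one in (a). It is thus also a quotient up to summands, with the same kernel. This gives the Mayer--Vietoris property, and hence (i).

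In (ii), morphisms in the quotient are obtained by inverting $\pi$, so the quotient embeds fully faithfully in $\Perf(\fZ_\eta)$. If $\fZ$ is affine, the image is dense because it contains the structure sheaf.

In general, let $P\in\Perf(\fZ_\eta)$. A dense stable subcategory contains $M\oplus M[1]$ for every object $M$. By induction, after replacing $P$ by $P\oplus P[1]$, we may assume that $P$ has perfect models $P_\fU$ and $P_\fV$. A multiple of the gluing isomorphism by a power of $\pi$ lifts to a morphism $P_\fU|_\fW\to P_\fV|_\fW$, whose fibre $Q$ is torsion. After the same replacement once more, $Q$ has class zero.

Extend $Q\to P_\fU|_\fW$ by (b). The cone of $\widetilde Q\to P_\fU$ glues with $P_\fV$ to a perfect complex on $\fZ$, and its generic fibre is isomorphic to $P$.
\end{proof}

\begin{proposition}\label{transfer}
Consider the category of rigid spaces $T$ smooth over $Y$, not necessarily quasi-compact, with all $Y$-morphisms. There is a natural transformation
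\[
t\colon\KU(X_T)\longrightarrow\KU(T)
\]
which commutes with $\beta$ on homotopy groups, and a homotopy, natural in $T$, between $t\circ\cl$ and $\cl\circ Rf_{T*}(-\otimes\ff_T)$. Here $f_T$ and $\ff_T$ are the base changes of $f$ and $\ff$.
\end{proposition}

\begin{proof}
The source and target of $t$ are hypersheaves in $T$. So it suffices to construct $t$ and the homotopy on the full subcategory of affinoids $T$ that map into the generic fibre of an affine open of $\fY'$. Such a $T$ is reduced, so $B'=\oo(T)^\circ$ is an admissible $R$-algebra \cite[\S 6.4]{BGR}. Thus $\fT=\Spf B'$ is a model of $T$ over $\fY'$, functorial in $T$.

\emph{Step 1: continuous $K$-theory.} Put
\[
K^c(\fZ)=L\cofib\bigl(K^t(\fZ)\to\varprojlim K(\fZ_n)\bigr).
\]
By Lemma \ref{loc}(i) and Zariski descent for the derived schemes $\fZ_n$, this is a Zariski sheaf on $\fX_\fT$. Lemma \ref{loc}(ii) gives natural maps $LK(\fZ_\eta)\to K^c(\fZ)$. By Lemma \ref{aff}, the Zariski sheafification of their source is $\fZ\mapsto\KU(\fZ_\eta)$. We obtain a factorization, natural in $T$,
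\begin{equation}\label{fact}
K(X_T)\xrightarrow{\ \cl\ }\KU(X_T)\longrightarrow K^c(\fX_\fT).
\end{equation}

On connective $K$-theory, $K(B')\to\varprojlim K(B'/\pi^n)$ is an $\ell$-adic equivalence. If $\ell\ne\operatorname{char}k$, this is Gabber's rigidity theorem \cite{Ga}. If $\ell=\operatorname{char}k$, it is $\ell$-adic continuity for $\ell$-torsion-free rings henselian along $\ell$ \cite[Theorem 5.22]{CMM}. Since $L$ kills spectra that are bounded above, we get
\begin{equation}\label{cont}
\KU(T)\simeq LK(T)\simeq K^c(\fT).
\end{equation}

\emph{Step 2: direct image.} Let $P$ be perfect on $(\fX_\fT)_n$, and let $\fK_n$ be the pullback of $\fK$ to this derived scheme. By Lemma \ref{kernel}, $P\otimes\fK_n$ is bounded with coherent homology, and has finite Tor-amplitude over $B'/\pi^n$. By Kiehl's finiteness theorem for proper finitely presented morphisms \cite{Ki}, $R\Gamma(P\otimes\fK_n)$ has coherent homology. It has finite Tor-amplitude, as one sees on a finite \v Cech complex. Hence it is perfect.

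We obtain functors $\Perf((\fX_\fT)_n)\to\Perf(\fT_n)$. All fibre products being derived, the base change maps are equivalences, so these functors are natural in $n$ and $T$. Their limit $\Perf(\fX_\fT)\to\Perf(\fT)$ is $R$-linear and therefore preserves torsion objects. On generic fibres it induces $Rf_{T*}(-\otimes\ff_T)$.

Taking cofibres in $K$-theory gives a natural map $K^c(\fX_\fT)\to K^c(\fT)$, compatible with $K(X_T)\to K(T)$. With \eqref{fact} and \eqref{cont}, this defines $t$ and the homotopy. All the maps used are linear over $LK(R)$, and $\beta$ lifts to $\pi_2LK(R)$ because roots of unity lie in $R$. So $t$ commutes with $\beta$.
\end{proof}

We now translate $t$ into a cohomology class.

\begin{proposition}\label{alpha}
There is a class $\alpha\in H^{\rm even}(X)$ with the following property. Let $S$ be a smooth space, $f_S=\id_S\times f$, $W\subset S\times Y$ a closed analytic subset and $Z=f_S^{-1}(W)$. For every perfect complex $P$ on $S\times X$ that is acyclic outside $Z$,
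\begin{equation}\label{key}
\ch_W\bigl(Rf_{S*}(P\otimes\pr_X^*\ff)\bigr)=f_{S*}\bigl[\ch_Z(P)\,\pr_X^*\alpha\bigr]
\end{equation}
in $H^*_W(S\times Y)$.
\end{proposition}

\begin{proof}
Let $M=f_*\Sph_X$, a sheaf of spectra on $Y$. The functor $f_*$ has finite cohomological dimension and the spectrum $H\Lambda_m$ has finite skeleta. Hence $M/\ell$ is bounded below and $M\otimes H\Lambda_m=Rf_*\Lambda_m$.

By (T2), the mapping spectrum $\Map(M,(H\Lambda_1)_Y)$ is $R\Gamma(X,\omega_{X,1})$, which is bounded. By Postnikov towers, $\Phi(E)=\Map(M,E_Y)$ has finite amplitude.

On the \'etale site of $Y$, $t$ is a map $f_*\KU_X\to\KU_Y$. Apply \eqref{dec} to its composite $t^0$ with the unit $M\to f_*\KU_X$:
\[
Nt^0=\sum_j\beta^jt_j,\qquad t_j\colon M\to\Sigma^{2j}\Sph_Y.
\]
Tensoring $t_j$ with $H\Lambda_m$ gives a $\Lambda_m$-linear map $Rf_*\Lambda_m\to\Lambda_m[2j]$. By (T2) it equals $\Tr_f\circ Rf_*(a_{j,m})$ for a unique class $a_{j,m}\in H^{\rm even}(X,\Lambda_m)$. By uniqueness these classes are compatible as $m$ varies, and define $a_j\in H^{\rm even}(X)$. Put $\alpha=N^{-1}\sum_ja_j$.

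The base change map $\pr_Y^*M\to f_{S*}\Sph_{S\times X}$ is an $\ell$-adic equivalence. Indeed, both sides are bounded below modulo $\ell$, and by (T4) the map is an equivalence after tensoring with $H\Lambda_1$. So each $t_j$ pulls back to a map
\[
t_{j,S}\colon f_{S*}\Sph_{S\times X}\to\Sigma^{2j}\Sph_{S\times Y}.
\]
By (T4), $t_{j,S}\otimes H\Lambda_m$ is cup product with $\pr_X^*a_{j,m}$ followed by $\Tr_{f_S}$. Moreover $t$ is natural for the projections $S\times U\to U$, with $U$ \'etale over $Y$. Hence, on the \'etale site of $S\times Y$, the restriction of $Nt$ to $f_{S*}\Sph_{S\times X}$ is $\sum_j\beta^jt_{j,S}$.

Now let $x=\cl(P)\in\pi_0\KU_Z(S\times X)$, and write $N'x=\sum_i\beta^ix_i$ as in \eqref{dec}. Since $t$ commutes with $\beta$,
\[
NN'\,t(x)=\sum_{i,j}\beta^{i+j}\,t_{j,S}(x_i)\quad\text{in }\pi_0\KU_W(S\times Y).
\]
Therefore
\[
NN'\ch(t(x))=\sum_{i,j}f_{S*}\bigl[h(x_i)\pr_X^*a_j\bigr]=NN'f_{S*}\bigl[\ch_Z(P)\pr_X^*\alpha\bigr].
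\]
Finally $t(x)=\cl\bigl(Rf_{S*}(P\otimes\pr_X^*\ff)\bigr)$ with supports in $W$, because the homotopy of Proposition \ref{transfer} is natural for the inclusion of the complement of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GRR} in characteristic zero]
Let $\delta\colon X\to X\times X$ be the diagonal and $\gamma=(\id_X\times f)\circ\delta$ the graph of $f$. Their normal bundles are $T_X$ and $f^*T_Y$.

Apply \eqref{key} with $S=X$, $W=\gamma(X)$ and $P=\delta_*\oo_X$. The complex on the left is $\gamma_*\ff$. Evaluating both sides by Proposition \ref{closed}, (T1) and the projection formula, we find
\[
\gamma_*\bigl[\ch(\ff)\,f^*\td(Y)^{-1}\bigr]=\gamma_*\bigl[\td(X)^{-1}\alpha\bigr]\quad\text{in }H^*_W(X\times Y).
\]
With these supports $\gamma_*$ is bijective, so $\alpha=\ch(\ff)\td(X)f^*\td(Y)^{-1}$. On the other hand, \eqref{key} with $S$ a point, $W=Y$ and $P=\oo_X$ reads $\ch(Rf_*\ff)=f_*\alpha$.
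\end{proof}

We turn to singular spaces.

\begin{definition}
For a space $X$, let $G'(X)$ be the colimit of the groups $G_0(V)$, under direct images, over the category of proper maps $V\to X$ with $V$ smooth.
\end{definition}

\begin{lemma}\label{descent}
The natural map $G'(X)\to G_0(X)$ is bijective.
\end{lemma}

\begin{proof}
Let $b\colon\widetilde X\to X$ be a proper map that is an isomorphism outside a closed analytic subspace $Z$, and put $E=b^{-1}(Z)$. The functors $b^*$ and $b_*$ are inverse equivalences between coherent sheaves on $X$ modulo those supported in $Z$ and coherent sheaves on $\widetilde X$ modulo those supported in $E$. The higher direct images are supported in $Z$. Quillen's localization and d\'evissage theorems thus give a Mayer--Vietoris sequence, which ends with
\begin{equation}\label{MV}
G_0(E)\to G_0(\widetilde X)\oplus G_0(Z)\to G_0(X)\to0.
\end{equation}
If $X$ is reduced, we can take $\widetilde X$ smooth and $Z$, $E$ nowhere dense \cite[Theorem 5.2.2]{Te2}. Neither $G_0$ nor $G'$ changes on passing to $X_{\rm red}$. In particular, by induction, $G_0$ of any space of dimension $n$ is generated by direct images from smooth spaces of dimension at most $n$. This proves surjectivity.

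For injectivity we use induction on $\dim X$. Assume that $X$ is reduced and choose $b$ as above. We claim that $G'(\widetilde X)\oplus G'(Z)\to G'(X)$ is onto.

Let $g\colon V\to X$ be proper with $V$ smooth and connected, and let $\xi\in G_0(V)$. We argue by induction on $\dim V$. If $g(V)\subset Z$, there is nothing to prove. Otherwise, let $V'$ be a resolution of the component of $V\times_X\widetilde X$ that dominates $V$. The map $V'\to V$ is an isomorphism outside a nowhere dense analytic subset. By \eqref{MV} for this map, $\xi$ is the sum of a direct image from $V'$ and of direct images from smooth spaces of smaller dimension. The first term comes from $G'(\widetilde X)$, and the others are covered by induction. This proves the claim.

An element in the kernel of $G'(X)\to G_0(X)$ therefore lifts to
\[
G'(\widetilde X)\oplus G'(Z)=G_0(\widetilde X)\oplus G_0(Z).
\]
By \eqref{MV} the lift comes from $G_0(E)=G'(E)$, so it maps to zero in $G'(X)$.
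\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} in characteristic zero]
For $g\colon V\to X$ proper with $V$ smooth and $\xi\in G_0(V)$, properties (i)--(iii) force
\[
\tau_X(g_*\xi)=g_*\bigl(\ch(\xi)\td(V)\cap[V]\bigr).
\]
By Theorem \ref{GRR} the right side defines a homomorphism on $G'(X)$, hence on $G_0(X)$ by Lemma \ref{descent}. Property (i) follows from (T1), property (ii) from the projection formulas, and (iii) holds by definition.
\end{proof}

\section{Proof of Theorem \ref{Main} in positive characteristic}

Assume now that $\operatorname{char}C=p>0$, so that $\ell$ is invertible in $k$.

\begin{lemma}\label{spec}
For a quasi-compact admissible formal scheme $\fU$, the map $LG(\fU)\to LG(\fU_\eta)$ is an equivalence.
\end{lemma}

\begin{proof}
By localization and d\'evissage, its fibre is $LG(\fU\otimes R/\varpi)$ for any pseudo-uniformizer $\varpi$. Choose a coefficient field $k\subset R$. Since $k=\varinjlim_\varpi R/\varpi$, finite presentation allows us to choose $\varpi$ so that $\fU\otimes R/\varpi\simeq\fU_s\otimes_kR/\varpi$. It suffices to show that $LG(Y\otimes_kR/\varpi)=0$ for every $k$-scheme $Y$ of finite type.

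By localization, d\'evissage and noetherian induction, we may assume that $Y$ is integral and replace it by any nonempty open subset. As $LG/\ell$ commutes with the filtered colimit over these opens, we are reduced to the ring $k(Y)\otimes_kR/\varpi$.

This ring is $V/\varpi$, where $V$ is the local ring of $Y\otimes_kR$ at the generic point of the special fibre. The ring $V$ is the Gauss valuation ring of $C(Y)$; its value group is that of $C$, hence divisible. Finitely presented $V$-modules have projective dimension at most one, so $LG(V/\varpi)$ is the fibre of $LK(V)\to LK(\Frac V)$.

Theorem \ref{Thom} applies to $\Spec V$ and to its generic point $j$. The strict henselization of $V$ has divisible value group and separably closed residue field, so its fraction field has a pro-$p$ absolute Galois group. Hence $Rj_*\Lambda_1=\Lambda_1$, and $\KU(\Spec V)\to\KU(\Spec\Frac V)$ is an equivalence.
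\end{proof}

The functor $-\otimes^L_Rk$ preserves bounded coherent complexes. It therefore gives a specialization map
\[
\spe\colon LG(\fU_\eta)\simeq LG(\fU)\longrightarrow LG(\fU_s).
\]
This map commutes with \'etale pullback. It also commutes with proper direct image, by the finiteness theorem for proper maps of admissible formal schemes \cite{FK} and the projection formula.

For a separated $k$-scheme $Y$ of finite type, let $\g_Y$ be the hypersheaf $LG$ of Theorem \ref{Thom}. Choose a compactification $j\colon Y\to\overline Y$, and let $\Gamma_c(Y,-)$ be the $\ell$-completion of $\Gamma(\overline Y,j_!-)$. There is a map
\[
\textstyle\int_Y\colon\Gamma_c(Y,\g_Y)\to LG(\overline Y)\to LK(k).
\]
If $g\colon Y\to Y'$ is proper, then $\int_Y=\int_{Y'}\circ\, g_*$, where $g_*$ is induced by the direct image $g_*\g_Y\to\g_{Y'}$. To see this, extend $g$ to a map $\bar g$ of compactifications and use the proper base change isomorphism $j'_!g_*\simeq\bar g_*j_!$. The case $g=\id$ shows that $\int_Y$ does not depend on $\overline Y$.

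Let $X$ be a space with model $\fX$, and let $\nu$ be the morphism of \'etale sites from $X$ to $\fX_s$. We have
\[
R\Gamma_c(X,\Lambda_m)=R\Gamma_c(\fX_s,R\nu_*\Lambda_m),
\]
compatibly with proper pullback \cite[Theorem 5.7.6]{Hu}. The cohomology groups are finite, because $R\nu_*\Lambda_m$ is constructible \cite{Be}. By duality, $H_i(X)$ is the dual of the finite-dimensional $\Q_\ell$-vector space $H^i_c(X)$.

Put $\KU_c(\fX)=\Gamma_c(\fX_s,\nu_*\KU_X)$. Lemma \ref{rat} gives a bijection
\[
\ch\colon\pi_0\KU_c(\fX)\otimes\Q\xrightarrow{\ \sim\ }H_c^{\rm even}(X).
\]

Let $\ff$ be a bounded coherent complex on $X$. For $\fU$ affine and \'etale over $\fX$, consider the composite
\[
\KU(\fU_\eta)\simeq LK(\fU_\eta)\xrightarrow{\ \otimes\ff\ }LG(\fU_\eta)\xrightarrow{\ \spe\ }LG(\fU_s).
\]
These maps are natural in $\fU$ and define a map of sheaves $s_\ff\colon\nu_*\KU_X\to\g_{\fX_s}$.

\begin{definition}
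Let $\tau_X(\ff)\in\bigoplus_iH_{2i}(X)$ be the class such that
\[
\langle\tau_X(\ff),\ch(x)\rangle=\textstyle\int_{\fX_s}s_\ff(x)\in\pi_0LK(k)=\Z_\ell
\]
for all $x\in\pi_0\KU_c(\fX)$.
\end{definition}

\begin{lemma}\label{cov}
The class $\tau_X(\ff)$ does not depend on $\fX$, is additive in $\ff$, and satisfies {\rm(i)} and {\rm(ii)} of Theorem \ref{Main}.
\end{lemma}

\begin{proof}
Additivity follows from the additivity theorem of $K$-theory. For $P$ perfect, $s_{P\otimes\ff}$ is multiplication by $\cl(P)$ followed by $s_\ff$. This gives (ii).

Let $g\colon\fX\to\fY$ be a model of a proper map $f$; it is proper by \cite{Te1}. Let $\fV$ be affine and \'etale over $\fY$, and put $\fU=\fV\times_\fY\fX$. The map $s_\ff\circ\cl\colon K(\fU_\eta)\to LG(\fU_s)$ equals $\spe\circ(-\otimes\ff)$, because the two agree naturally on affines and the target is a sheaf.

Now $\spe$ commutes with direct image, and $Rf_*(f^*P\otimes\ff)=P\otimes Rf_*\ff$. Hence the composite
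\[
\nu_*\KU_Y\xrightarrow{\ f^*\ }g_*\nu_*\KU_X\xrightarrow{\ s_\ff\ }g_*\g_{\fX_s}\longrightarrow\g_{\fY_s}
\]
is $s_{Rf_*\ff}$. Applying $\int_{\fY_s}$, we get
\begin{equation}\label{dual}
\langle\tau_Y(Rf_*\ff),\ch(y)\rangle=\langle\tau_X(\ff),\ch(f^*y)\rangle
\end{equation}
for $y\in\pi_0\KU_c(\fY)$. As $f_*$ is dual to $f^*$, this is (i). Any two models of $X$ are dominated by a third, so the case $f=\id$ gives independence of the model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} in positive characteristic]
Only (iii) remains. Let $X$ be smooth and connected of dimension $d$. Write $\tau_X(\oo_X)=u\cap[X]$, with $u=\sum u_i$ and $u_i\in H^{2i}(X)$.

First we show that $u_0=1$. Let $z$ be a classical point of $X$, with specialization $\bar z\in\fX_s$. The class $\cl(\oo_z)$ is a section of $\nu_*\KU_X$ supported at $\bar z$, so it defines an element of $\pi_0\KU_c(\fX)$. By Proposition \ref{closed}, its Chern character is the class of $z$ in $H^{2d}_c(X)$. The sheaf $\oo_z$ has as a model the structure sheaf of a section $\Spf R\to\fX$, whose reduction is $\oo_{\bar z}$. Thus $u_0=\int_{\fX_s}[\oo_{\bar z}]=1$.

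Next, let $\varphi$ be the absolute Frobenius of $X$, of $\fX$, of $\fX_s$ and of a compactification of $\fX_s$. It is finite and acts as the identity on \'etale sites. Frobenius is bijective on $R$ and on $k$, so $\varphi_*$ commutes with $\spe$, and it acts trivially on $\pi_0LK(k)$. The proof of \eqref{dual} therefore applies to $\varphi$ and gives
\[
\langle\tau_X(\varphi_*\oo_X),\ch(x)\rangle=\langle\tau_X(\oo_X),\ch(\varphi^*x)\rangle.
\]

By naturality in Theorem \ref{Thom}, the endomorphism $\varphi^*$ of $\KU_X$ is induced by the action of Frobenius on $\KU=LK(C)$. This action raises roots of unity to the $p$-th power, so it sends $\beta$ to $p\beta$. Hence $\ch\circ\varphi^*=\psi\circ\ch$, where $\psi$ is multiplication by $p^i$ in degree $2i$.

The sheaf $\varphi_*\oo_X$ is locally free, and $u_i$ pairs with $H_c^{2d-2i}(X)$. Using (ii), we obtain $\ch(\varphi_*\oo_X)\,u=\sum_ip^{d-i}u_i$. Applying $\psi$ gives
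\begin{equation}\label{frob}
\ch(\varphi^*\varphi_*\oo_X)\,\psi(u)=p^du.
\end{equation}

We compute the first factor as in \cite{PR}. If $I$ is the ideal of the diagonal, then $\varphi^*\varphi_*\oo_X$ is the quotient of $\oo_{X\times X}$ by the $p$-th powers of sections of $I$. In \'etale coordinates one sees that its $I$-adic graded algebra is the quotient of $\operatorname{Sym}\Omega^1_X$ by the $p$-th powers of one-forms. If $\xi_1,\dots,\xi_d$ are the Chern roots of $T_X$, it follows that
\[
\ch(\varphi^*\varphi_*\oo_X)=\prod_{a=1}^d\frac{1-e^{-p\xi_a}}{1-e^{-\xi_a}}=p^d\,\frac{\td(X)}{\psi(\td(X))}.
\]
So \eqref{frob} says that $u\td(X)^{-1}$ is fixed by $\psi$. This class therefore lies in degree zero, where it equals $u_0=1$. Hence $u=\td(X)$.
\end{proof}

On a smooth space every coherent sheaf is perfect, so Theorem \ref{GRR} in characteristic $p$ follows from (i)--(iii).

\end{document}
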